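\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Doubling Inequality at the Boundary for Elliptic Problems of Any Order: a Necessary and Sufficient Condition for Strong Unique Continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

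\begin{document}
\maketitle

\noindent\textbf{Abstract.} We determine which elliptic boundary value problems of order $2m$ in dimension $n\ge2$ have the Strong Unique Continuation Property at the Boundary (SUCPB) for all bounded perturbations of order at most $m$. The principal symbol must be a power of a real quadratic form, and the Lopatinskii condition must persist for complex tangential frequencies. When these two conditions hold at a boundary point, we prove a doubling inequality there, for variable coefficients and curved boundaries. When one of them fails, we construct a smooth counterexample. In particular, the SUCPB holds for the isotropic Kirchhoff--Love plate under every elliptic boundary condition, the free edge included, and for polyharmonic operators in any dimension. It fails for the oblique derivative problem for the Laplacian when $n\geq3$.

\section{Introduction}

Let $L$ be an elliptic operator of order $2m$ in a domain $\Omega\subset\R^n$, let $\cB_1,\dots,\cB_m$ be boundary operators on an open portion $\Gamma$ of $\partial\Omega$, and let $x_0\in\Gamma$. The Strong Unique Continuation Property at the Boundary (SUCPB) is the implication
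\begin{equation}\label{sucpb}
\begin{cases}
Lu=0 \ \text{ in }\Omega,\\
\cB_1u=\dots=\cB_mu=0\ \text{ on }\Gamma,\\
\int_{\Omega\cap B_r(x_0)}|u|^2=O(r^k)\ \text{ as } r\to0,\ \forall k\in\N,
\end{cases}
\Longrightarrow\quad u\equiv0\ \text{ near }x_0 .
\end{equation}
Alessandrini, Rosset and Vessella \cite{ARV} formulated it in this generality, for arbitrary normal systems of boundary operators. Their motivation comes from inverse problems with unknown boundaries, where quantitative forms of \eqref{sucpb} lead to optimal stability estimates \cite{ABRV}, \cite{MRV19}, \cite{MRV23}.

For real second order equations with the standard boundary conditions, \eqref{sucpb} is classical, see \cite{AE}, \cite{KN}. In higher order it has been obtained one boundary condition at a time. The clamped isotropic plate was treated in \cite{ARV}. Morassi, Rosset and Vessella \cite{MRV20} strengthened this to a doubling inequality, and the supported plate followed in \cite{MRSV21}. These proofs are two-dimensional: they combine a conformal map with a reflection formula suited to the boundary condition. Very recently Liu, Tian and Yang \cite{LTY} obtained boundary doubling for clamped eigenfunctions of $\Delta^2$ in $C^\infty$ domains of any dimension. None of these works covers the free edge, operators of order six or more, or general boundary conditions. In the interior, strong unique continuation holds for products of second order operators having the same real principal part at the point \cite{CK}, and Alinhac \cite{Al} showed that it can fail in the presence of non-conjugate simple characteristic roots.

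The purpose of this paper is to answer the general question. Let $P(\zeta)$ and $b_k(\zeta)$ be the principal symbols of $L$ and $\cB_k$ at $x_0$, with $\Omega$ tangent to $\{x_n>0\}$. The relevant conditions are the following.
\begin{itemize}
\item[(I)] $P=cQ^m$, where $Q$ is a real positive definite quadratic form.
\item[(II)] $\det\big(\partial_{\zeta_n}^jb_k(\zeta)\big)_{1\le k\le m,\ 0\le j<m}\ne0$ for every $\zeta\in\C^n$ such that $Q(\zeta)=0$ and $\partial_{\zeta_n}Q(\zeta)\neq0$.
\end{itemize}
The usual Lopatinskii condition asks for (II) only when $\zeta'=(\zeta_1,\dots,\zeta_{n-1})$ is purely imaginary. Theorem \ref{main} shows that (I) and (II), at the single point $x_0$, give the doubling inequality
\begin{equation}\label{doubintro}
\int_{\Omega\cap B_{2r}(x_0)}|u|^2\le CN^k\int_{\Omega\cap B_{r}(x_0)}|u|^2 ,
\end{equation}
where $N$ is a quotient of norms of $u$ at a fixed scale, as in \cite{MRV20}. Theorem \ref{iff} shows that (I) and (II) are also necessary for the SUCPB to hold for all bounded perturbations of order at most $m$. Let us list some consequences.
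\begin{itemize}
\item In the plane, (II) is automatic. Thus \eqref{doubintro} holds for the isotropic plate under all elliptic boundary conditions, in particular at a free edge, which is the condition on the boundary of a cavity. The sixth order nanoplate equation, studied in the interior in \cite{MRSV22}, is covered too.
\item For $\Delta^m$ in any dimension, \eqref{doubintro} holds under the Dirichlet conditions, the Navier conditions, and all elliptic conditions invariant under tangential orthogonal transformations.
\item For an anisotropic plate whose symbol is not the square of a quadratic form, no normal elliptic boundary condition gives the SUCPB for all second order perturbations.
\item If $n\ge3$ and $\ell$ is a constant real vector, neither normal nor tangent to $\{x_n=0\}$, the SUCPB fails for $\Delta u=V_1\partial_nu+V_2u$ with the condition $\partial_\ell u=0$, for suitable smooth complex-valued $V_1,V_2$.
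\end{itemize}

The proof of \eqref{doubintro} uses two Carleman estimates. The first has the weight $|x|^{-\sigma}$ and applies at radii smaller than a negative power of the doubling index. The second has a regular weight, tilted towards the interior, and shows that the doubling index is almost monotone at the remaining radii. A matching of this kind, with a tilted weight, is used for the clamped bi-Laplacian in \cite{LTY}. What is new is the way in which the two estimates are obtained for a general problem. In the first, reflection is replaced by a polynomial identity that the Nullstellensatz extracts from (II). The second is deduced from the interior estimate by iterating a boundary layer inequality. This avoids the microlocal factorizations used for boundary Carleman estimates in \cite{BL}, \cite{LR}, \cite{LZ}, \cite{LTY}, and it tolerates characteristics of any multiplicity. The counterexamples follow a classical principle of non-uniqueness constructions, see \cite{Al}: two solutions are superposed, and each is modified only where the other is much larger.

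Section \ref{sec:not} contains the statements. Section \ref{sec:prel} collects the tools, including the two Carleman estimates. Section \ref{sec:doub} proves the doubling inequality and gives an application to the Cauchy problem. Section \ref{sec:nec} contains the counterexamples. The Carleman estimates are proved in the Appendix.

\section{Notation and main results}\label{sec:not}

We write $x=(x',x_n)$, $\R^n_+=\{x_n>0\}$, $B_r=B_r(0)$, $B_r^+=B_r\cap\R^n_+$ and $\zeta\cdot\zeta=\sum\zeta_j^2$ for $\zeta\in\C^n$. Functions and coefficients are complex-valued unless otherwise stated. The letters $C,c$ denote positive constants whose value may vary.

Let $P,b_1,\dots,b_m$ be homogeneous polynomials of degrees $2m$ and $m_1,\dots,m_m\le 2m-1$.

\begin{definition}
The problem $(P,b_k)$ is \emph{elliptic} if for every real $\xi'\ne0$ the polynomial $P(\xi',\cdot)$ has $m$ roots in each of the half-planes $\pm\im\zeta_n>0$, and the \emph{Lopatinskii condition} holds: the problem
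\begin{equation}\label{model}
P(\partial)w=0\ \text{ in }\R^n_+,\qquad b_k(\partial)w=0\ \text{ on }\{x_n=0\},\quad k=1,\dots,m,
\end{equation}
has no bounded solution $w=e^{i\xi'\cdot x'}U(x_n)\not\equiv0$. It is \emph{normal} if the $m_k$ are distinct and $b_k(e_n)\ne0$ for all $k$.
\end{definition}

Set $b_k^{(j)}=\partial_{\zeta_n}^jb_k$ and $\cM=(b_k^{(j)})_{1\le k\le m,\,0\le j<m}$. By Leibniz's formula,
\begin{equation}\label{leib}
b_k(\partial)(x_n^jh)=b_k^{(j)}(\partial)h\qquad\text{on }\{x_n=0\}.
\end{equation}
Hence (II) says that, for the vectors $\zeta$ considered there, \eqref{model} has no solution $p(x_n)e^{\zeta\cdot x}$ with $p\neq0$ a polynomial of degree less than $m$. In this form it is invariant under linear changes of variables preserving $\R^n_+$. When (I) holds we may therefore assume $Q=\zeta\cdot\zeta$, and (II) becomes
\begin{equation}\label{CL}
\det\cM(\zeta)\ne0\qquad\text{whenever }\ \zeta\in\C^n,\quad \zeta\cdot\zeta=0,\quad\zeta_n\ne0 .
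\end{equation}
The Lopatinskii condition is \eqref{CL} restricted to $\zeta=(i\xi',-|\xi'|)$.

\begin{rem}
If $n=2$, every $\zeta$ in \eqref{CL} is a multiple of $(\pm i,-1)$, so \eqref{CL} is the Lopatinskii condition. The same conclusion holds for any $n$ if the $b_k$ are polynomials in $\zeta_n$ and $\zeta'\cdot\zeta'$, because then $\det\cM$ is a constant multiple of a power of $\zeta_n$ on the cone $\zeta\cdot\zeta=0$. On the other hand, let $m=1$, $n\ge3$ and $b_1=\ell\cdot\zeta$, with $\ell$ real, $\ell'\ne0$, $\ell_n\ne0$. This problem is elliptic and normal. But \eqref{CL} fails at $\zeta=e+ie'$, where $e,e'$ are orthonormal vectors orthogonal to $\ell$ and $e$ is not tangential.
\end{rem}

We now describe the variable coefficient setting. Let $M\ge1$. We assume the following.

\medskip
\emph{i) Boundary.} $\Omega\cap B_1=\{x\in B_1: x_n>g(x')\}$, where $g(0)=0$, $\nabla g(0)=0$ and $\|g\|_{W^{2m,\infty}}\le M$. We set $\Gamma=\partial\Omega\cap B_1$.

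\medskip
\emph{ii) Operator.}
\begin{equation}\label{L}
L=A_m\cdots A_1+\sum_{j=0}^{m-1}R_jA_j\cdots A_1,\qquad A_j=\sum_{p,q}a_j^{pq}\partial_p\partial_q+\sum_pa_j^p\partial_p ,
\end{equation}
where the term with $j=0$ is $R_0$. The matrices $(a_j^{pq})$ are real, symmetric and equal to the identity at $0$. Moreover $\|a_j^{pq}\|_{W^{2m-1,\infty}}\le M$ and $\|a_j^{p}\|_{W^{2m-2,\infty}}\le M$. The operator $R_j$ has order at most $3(m-j)/2$ and measurable coefficients bounded by $M$.

\medskip
\emph{iii) Boundary operators.} $\cB_k$ has order $m_k\le2m-1$, and its coefficients have norm at most $M$ in $W^{2m-m_k,\infty}(\Omega\cap B_1)$. The principal symbols $b_k$ of the $\cB_k$ at $0$ satisfy \eqref{CL}.

\medskip
For $m\le2$, \eqref{L} allows all lower order terms with bounded coefficients. For $m=3$ it includes the inequality $|\Delta^3u|\le M(|D\Delta^2u|+\sum_{j\le4}|D^ju|)$ of nanoplate theory. Some restriction is needed when $m\geq 3$, already for weak unique continuation in the interior; see the discussion in \cite{MRSV22}.

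\begin{theo}[\textbf{Doubling inequality at the boundary}]\label{main}
Assume i)--iii). There exist $C,k>1$, only depending on $n,m,M$ and $b_1,\dots,b_m$, with the following property. Let $u\in H^{2m}(\Omega\cap B_1)$ satisfy $Lu=0$ in $\Omega\cap B_1$ and $\cB_1u=\dots=\cB_mu=0$ on $\Gamma$. If $u\not\equiv0$ in $\Omega\cap B_{1/C}$, then for every $r<1/C$
\begin{equation}\label{doub}
\int_{\Omega\cap B_{2r}}|u|^2\le CN^k\int_{\Omega\cap B_r}|u|^2,\qquad N=\frac{\int_{\Omega\cap B_1}|u|^2}{\int_{\Omega\cap B_{1/C}}|u|^2}.
\end{equation}
In particular the SUCPB holds at $0$.
\end{theo}

\begin{theo}[\textbf{Characterization of the SUCPB}]\label{iff}
Let $(P,b_k)$ be elliptic and normal. The problem
\begin{equation}\label{pert}
P(\partial)u=\sum_{|\beta|\le m}V_\beta\,\partial^\beta u\ \text{ in }B_1^+,\qquad b_k(\partial)u=0\ \text{ on }B_1\cap\{x_n=0\},
\end{equation}
has the SUCPB at $0$, in the class $H^{2m}$, for every choice of $V_\beta\in L^\infty(B_1^+)$ if and only if \textup{(I)} and \textup{(II)} hold.

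If \textup{(I)} or \textup{(II)} fails, there exist $u,V_\beta\in C^\infty(\overline{B_1^+})$, all vanishing to infinite order at $0$, such that \eqref{pert} holds and $u$ does not vanish identically in any neighbourhood of $0$.
\end{theo}

For the Kirchhoff--Love plate, let $\mathbb M(v)=B(1-\nu)\nabla^2v+B\nu\Delta v\,I_2$, where $B$ is the bending stiffness and $\nu$ is Poisson's coefficient. Let $\mathbf n,\mathbf t$ be the unit normal and tangent to $\Gamma$, and $s$ the arclength. The free edge conditions are
\begin{equation}\label{free}
\mathbb M(v)\mathbf n\cdot\mathbf n=0,\qquad \dv\mathbb M(v)\cdot\mathbf n+\partial_s\big(\mathbb M(v)\mathbf n\cdot\mathbf t\big)=0 .
\end{equation}

\begin{cor}\label{plate}
Let $n=2$. Assume i) with $m=2$, and let $\|B\|_{W^{2,\infty}},\|\nu\|_{W^{2,\infty}}\le M$, $B\ge1/M$ and $|\nu|\le1-1/M$. Let $v\in H^4(\Omega\cap B_1)$ solve $\dv\dv\mathbb M(v)=0$, with free, supported or clamped conditions on $\Gamma$. Then the conclusion of Theorem \ref{main} holds for $v$, with $C,k$ only depending on $M$.
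\end{cor}

\section{Preliminary results}\label{sec:prel}

In Sections \ref{sec:prel}, \ref{sec:doub} and in the Appendix we assume i)--iii). The map $x\mapsto(x',x_n-g(x'))$ is bi-Lipschitz, has Jacobian one, and is tangent to the identity at $0$. It preserves $H^{2m}$, the form \eqref{L}, the regularity in ii) and iii), and the symbols $b_k$. Since doubling inequalities can be iterated, it is enough to treat the case $g=0$, in a ball of fixed radius.

For small $r$, the function $u_r(x)=u(rx)$ solves in $B_4^+$ a problem of the same form, which we call the \emph{problem at scale $r$}. For that problem, with $\delta=Cr$,
\begin{equation}\label{small}
\begin{array}{l}\text{the coefficients of $A_j-\Delta$, $R_j$ and $\cB_k-b_k(\partial)$}\\ \text{have norm at most $\delta$ in the spaces of ii) and iii).}\end{array}
\end{equation}

Condition \eqref{CL} will be used through the following identity.

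\begin{lem}\label{null}
There exist an integer $K\ge1$ and polynomials $c_{jk}$, homogeneous of degree $K+j-m_k$ (zero if this number is negative), such that
\begin{equation}\label{ident}
\sum_{k=1}^mc_{jk}(\zeta)\,b_k^{(l)}(\zeta)\equiv\delta_{jl}\,\zeta_n^K\pmod{\zeta\cdot\zeta},\qquad 0\le j,l<m .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{CL}, $\zeta_n$ vanishes at the common zeros of $\det\cM$ and $\zeta\cdot\zeta$. Hilbert's Nullstellensatz gives $K\geq1$ and a polynomial $q$ with $\zeta_n^K\equiv q\det\cM$. Take $q$ times the adjugate of $\cM$, and keep in each entry the homogeneous component of the stated degree.
\end{proof}

All our constants depend on the $b_k$ only through $K$ and a bound for the coefficients of the $c_{jk}$.

Since \eqref{CL} contains the Lopatinskii condition, the $L^2$ estimates of \cite[Section 15]{ADN} apply. We use them in the following standard forms.

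\begin{lem}[Elliptic and Caccioppoli-type estimates]\label{adn}
Let $y\in\overline{\R^n_+}$, $\varrho>0$, and let $\|\cdot\|_\varrho$ be the norm of $L^2(B_\varrho(y)\cap\R^n_+)$. If $w\in H^{2m}$, $G_k\in H^{2m-m_k}$ and $b_k(\partial)w=G_k$ on $\{x_n=0\}$, then
\begin{equation}\label{local}
\sum_{j\le2m}\varrho^j\|D^jw\|_\varrho\le C\Big(\|w\|_{2\varrho}+\varrho^{2m}\|\Delta^mw\|_{2\varrho}+\sum_k\sum_{j\le 2m-m_k}\varrho^{m_k+j}\|D^jG_k\|_{2\varrho}\Big).
\end{equation}
Moreover, if $r$ is small and $1/4\le s<s+h\le3$, then
\begin{equation}\label{cacc}
\|u_r\|_{H^{2m}(B_s^+)}\le Ch^{-2m}\|u_r\|_{L^2(B^+_{s+h})}.
\end{equation}
\end{lem}

For $\sigma\in\R$ and an integer $s\geq 0$, let $V^s_\sigma$ be the Kondrat'ev space \cite{Ko} with norm
\[
\|w\|_{V^s_\sigma}^2=\sum_{|\beta|\le s}\int_{\R^n_+}|x|^{2|\beta|-2\sigma-n}|\partial^\beta w|^2 .
\]

\begin{prop}[\textbf{Carleman estimate with singular weight}]\label{sing}
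There exist $C,C_1\geq1$ with the following property. Let $\sigma\in\N+\frac12$, $\sigma>1$. Let $w\in H^{2m}(\R^n_+)$ vanish near $0$ and near infinity, and let $b_k(\partial)w=G_k$ on $\{x_n=0\}$. Then
\begin{equation}\label{singest}
\|w\|_{V^{2m}_\sigma}\le C\sigma^{C_1}\Big(\|\Delta^mw\|_{V^0_{\sigma-2m}}+\sum_k\|G_k\|_{V^{2m-m_k}_{\sigma-m_k}}\Big).
\end{equation}
\end{prop}

For a weight $\psi$ and a parameter $\tau\ge1$, we set
\[
\|w\|_{s,\psi}^2=\sum_{|\beta|\le s}\tau^{2(s-|\beta|)}\int_{\R^n_+}e^{2\tau\psi}|\partial^\beta w|^2 .
\]
For small $\mu>0$ let
\begin{equation}\label{phi}
\phi=t+\mu t^2,\qquad t=-\log|x-\mu e_n| .
\end{equation}
In the shell $\{1/8\le|x|\le3\}$ the derivatives of $\phi$ are bounded uniformly in $\mu$, and
\begin{equation}\label{phiprop}
\big|\phi+\log|x|\big|\le C\mu,\qquad \partial_n\phi\ge\mu/20\ \text{ on }\{x_n=0\}.
\end{equation}

\begin{prop}[\textbf{Carleman estimate with tilted weight}]\label{reg}
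There exist $\mu_0>0$ and $C_2\geq1$ with the following property. Let $\mu\le\mu_0$ and $\tau\ge\mu^{-C_2}$, and assume \eqref{small} with $\delta\le\mu^{C_2}$. Let $w\in H^{2m}(\R^n_+)$ and $G_k\in H^{2m-m_k}(\R^n_+)$ be supported in $\{1/4\le|x|\le2\}$, with $\cB_kw=G_k$ on $\{x_n=0\}$. Then
\begin{equation}\label{regest}
\|w\|_{2m,\phi}\le\mu^{-C_2}\tau^{m/2}\Big(\|Lw\|_{0,\phi}+\sum_k\|G_k\|_{2m-m_k,\phi}\Big).
\end{equation}
\end{prop}

The values of $C_1$ and $C_2$ play no role. It only matters that the losses in $\sigma$ and $1/\mu$ are polynomial.

\section{Proof of the doubling inequality}\label{sec:doub}

We set $S(r)=\|u\|_{L^2(B_r^+)}$, $\cN(r)=\log_2\big(S(2r)/S(r)\big)$ and $a=1/(2C_1)$.

\begin{lem}\label{smallscale}
There exists $r_1>0$ such that, if $R\le r_1$, $S(R)>0$ and $\cN(R)\le R^{-a}$, then $S(r)>0$ and $\cN(r)\le C(1+\cN(R))$ for every $r\le R/2$.
\end{lem}

\begin{proof}
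Let $\chi$ be a radial cut-off function, equal to $1$ for $3r/4\le|x|\le3R/2$ and supported in $\{r/2\le|x|\le7R/4\}$, with $|D^j\chi|\le C|x|^{-j}$. We apply \eqref{singest} to $w=\chi u$, with
\[
\Delta^mw=[L,\chi]u+(\Delta^m-L)w,\qquad G_k=[\cB_k,\chi]u+(b_k(\partial)-\cB_k)w .
\]
The leading coefficients of $\Delta^m-L$ and $b_k(\partial)-\cB_k$ are $O(|x|)$. Every lower order term, and every derivative falling on a coefficient, also gains a factor $|x|$. So the terms containing $w$ contribute at most $C\sigma^{C_1}R\|w\|_{V_\sigma^{2m}}$, and they are absorbed if
\begin{equation}\label{adm}
C\sigma^{C_1}R\le1/2 .
\end{equation}
We bound the commutators by \eqref{cacc} at the scales $r$ and $R$. With $\theta=\sigma+n/2$, we obtain for $r\le\rho\le R$
\begin{equation}\label{three}
\rho^{-\theta}S(\rho)\le C\sigma^{C_1}\Big((r/2)^{-\theta}S(r)+(3R/2)^{-\theta}S(2R)\Big).
\end{equation}
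Let $\sigma>1$ be the least element of $\N+\frac12$ with $C\sigma^{C_1}(2/3)^\theta2^{\cN(R)}\le1/2$. Then $\sigma\le C(1+\cN(R))\le CR^{-a}$, so \eqref{adm} holds if $r_1$ is small. The contribution of $S(2R)$ to \eqref{three} is at most $\frac12R^{-\theta}S(R)$. Taking $\rho=R$, we see that it does not exceed the contribution of $S(r)$; in particular $S(r)>0$. Taking $\rho=2r$, we get $S(2r)\le2C\sigma^{C_1}4^\theta S(r)$.
\end{proof}

\begin{lem}\label{mono}
There exist $r_2,\epsilon>0$ such that, if $r\le r_2$ and $S(r)>0$, then $S(r/2)>0$ and
\[
\cN(r/2)\le(1+Cr^\epsilon)\max\{\cN(r),r^{-a}\}.
\]
\end{lem}

\begin{proof}
Let $\epsilon=a/(C_2+2)$, $\mu=r^\epsilon$ and $\tau\ge r^{-a}=\mu^{-C_2-2}$. For small $r$ we have $\delta=Cr\le\mu^{C_2}$, so Proposition \ref{reg} applies to the problem at scale $r$. Let $\chi=1$ for $\frac12-\mu\le|x|\le2-2\mu$, with support in $\{\frac12-2\mu\le|x|\le2-\mu\}$ and $|D^j\chi|\le C\mu^{-j}$. We take $w=\chi u_r$ and $G_k=[\cB_k,\chi]u_r$, and we bound the commutators by \eqref{cacc} with $h=\mu$. Since $\mu\tau\ge\tau^{1/2}$, any fixed power of $\tau/\mu$ is at most $2^{\mu\tau}$ when $r$ is small. By \eqref{phiprop} we find
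\[
S(r)\le2^{C\mu\tau}\big(2^{\tau}S(r/2)+2^{-\tau}S(2r)\big).
\]
Choose $\tau=(1+(2C+2)\mu)\max\{\cN(r),r^{-a}\}$. Then $(1-C\mu)\tau\ge\cN(r)+1$, so the contribution of $S(2r)$ is at most $S(r)/2$. Hence $S(r/2)>0$ and $\cN(r/2)\le1+(1+C\mu)\tau\le(1+(C+1)\mu)\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho_i=2^{-i}\min\{r_1,r_2\}$. If the constant $C$ in the statement is large enough, then $S(\rho_0)>0$ and $4^{\cN(\rho_0)}\le N$. As long as $\cN(\rho_i)>\rho_i^{-a}$, Lemma \ref{mono} gives $\cN(\rho_{i+1})\le(1+C\rho_i^\epsilon)\cN(\rho_i)$. The product of these factors converges, while $\rho_i^{-a}\to\infty$. Therefore there is a first index $i_0$ with $\cN(\rho_{i_0})\le\rho_{i_0}^{-a}$, and $\cN(\rho_i)\le C\cN(\rho_0)$ for all $i\le i_0$. Lemma \ref{smallscale} with $R=\rho_{i_0}$ now gives
\[
\cN(\rho_i)\le C(1+\cN(\rho_0))\qquad\text{for every }i .
\]
For $\rho_{i+1}<r\le\rho_i$ we have $\cN(r)\le\cN(\rho_i)+\cN(\rho_{i+1})$, and \eqref{doub} follows. Iterating \eqref{doub} bounds $S(r)$ from below by a constant times a power of $r$, which gives the SUCPB.
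\end{proof}

\begin{proof}[Proof of Corollary \ref{plate}]
After division by $B$, the equation is $\Delta^2v$ plus lower order terms with bounded coefficients. The boundary operators have the regularity required in iii), because $\mathbf n,\mathbf t\in W^{3,\infty}$. Up to constant factors, and with $\nu=\nu(0)$, the symbols of \eqref{free} are
\[
b_1=\zeta_2^2+\nu\zeta_1^2,\qquad b_2=\zeta_2^3+(2-\nu)\zeta_1^2\zeta_2 .
\]
Modulo $\zeta\cdot\zeta$,
\[
\cM\equiv\begin{pmatrix}(1-\nu)\zeta_2^2&2\zeta_2\\(\nu-1)\zeta_2^3&(1+\nu)\zeta_2^2\end{pmatrix},\qquad\det\cM\equiv(1-\nu)(3+\nu)\zeta_2^4 .
\]
The supported conditions give $\det\cM=2\zeta_2$, and the clamped ones give $\det\cM=1$. In each case \eqref{ident} holds with $K=4$ and with coefficients bounded in terms of $M$.
\end{proof}

The next consequence extends the application to the Cauchy problem given in \cite{MRV20}.

\begin{cor}
Let $u$ be a solution as in Theorem \ref{main}. Suppose that the traces of $D^ju$, $j\le2m-1$, vanish on a measurable set $E\subset\Gamma$ having density one at $0$. Then $u\equiv0$ near $0$.
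\end{cor}

\begin{proof}
Otherwise, by \eqref{doub} and \eqref{cacc}, the functions $u_r/\|u_r\|_{L^2(B_1^+)}$ are bounded in $H^{2m}(B_2^+)$. Along a sequence $r\to0$ they converge weakly in $H^{2m}$ and strongly in $L^2$, and their traces up to order $2m-1$ converge in $L^2$. The limit $u_0$ has unit norm in $L^2(B_1^+)$ and satisfies $\Delta^mu_0=0$. By the density assumption, its Cauchy data vanish on $B_2\cap\{x_n=0\}$. Its extension by zero is then polyharmonic in $B_2$, hence analytic, hence zero. This is a contradiction.
\end{proof}

\section{Proof of the characterization}\label{sec:nec}

If (I) and (II) hold, a linear change of variables brings \eqref{pert} within Theorem \ref{main}. It remains to construct the counterexamples. By dilation, it suffices to do so in some half-ball. In this section $w$ denotes a complex variable.

Let $\varepsilon,\gamma>0$ be small, and set
\[
F(w)=\exp(-w^{-\gamma})\ \text{ on }\C\setminus(-\infty,0],\qquad\Sigma=\{w:|\arg(-w)|\le\varepsilon\}\cup\{0\},
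\]
with the principal branch of $w^{-\gamma}$. Let $\chi$ be smooth on $\C\setminus\{0\}$ and homogeneous of degree $0$, equal to $1$ outside $\Sigma$ and to $0$ near the negative axis. Let $\cE$ be the space of $\varphi\in C^\infty(\C)$ such that, for every $l$,
\[
|D^l\varphi(w)|\le C_l|w|^{-C_l}\exp\big(-|w|^{-\gamma}\cos\pi\gamma\big),\qquad0<|w|\le1 .
\]
It contains all the functions $\chi F^{(j)}$. Given a real-linear map $w_i:\R^n\to\C$, let $\cE(w_i)$ be the space of finite sums $\sum x_n^j\varphi_j(w_i(x))$ with $\varphi_j\in\cE$. This space is stable under differentiation, and its elements vanish to infinite order at $0$. We put
\[
S_i=\{x\in\overline{\R^n_+}:w_i(x)\in\Sigma\},\qquad S_i^*=S_i\setminus\{w_i=0\}.
\]

For a polynomial $p=\sum p_jx_n^j$, a linear form $z=\zeta\cdot x$ and $a\in\C\setminus\{0\}$, define
\[
W[p,z,a]=\sum_jp_j(ax_n)^j(\chi F^{(j)})(az)\in\cE(az).
\]
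We shall use the following \emph{transfer rule}. Suppose that $\sum_lp_l(x_n)e^{z_l}$ solves \eqref{model}, that each term solves the equation, and that the forms $z_l$ agree on $\{x_n=0\}$. Then each $W[p_l,z_l,a]$ solves the equation where $az_l\notin\Sigma$, and their sum satisfies the boundary conditions where $az_l\notin\Sigma$. Indeed, by homogeneity the hypotheses hold for $\sum_lp_l(\lambda x_n)e^{\lambda z_l}$ for every $\lambda$. Differentiating at $\lambda=0$ gives the claim with $\chi=1$ and any polynomial in place of $F$. The identities involve only a finite jet of $F$ at one point, so they hold for $F$.

\begin{lem}\label{glue}
Let $\kappa>1$, and let $\gamma$ be so small that $\cos\pi\gamma>\kappa^{-\gamma}$. Let $u\in C^\infty(\overline{\R^n_+})$ satisfy $P(\partial)u=f_1+f_2$, where $f_i\in\cE(w_i)$ vanishes outside $S_i$. Assume $S_1^*\neq\emptyset$. Assume also that, for $\{i,i'\}=\{1,2\}$,
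\begin{equation}\label{dom}
|w_{i'}|\ge\kappa|w_i|\ \text{ on }S_i^*,\qquad T_iu=c_iF^{(d_i)}(w_{i'})+e_i\ \text{ near }S_i^* ,
\end{equation}
where $T_i$ is a constant coefficient operator, $c_i\ne0$, $d_i\geq0$ and $e_i\in\cE(w_i)$. Then, near $0$, $P(\partial)u=V_1T_1u+V_2T_2u$ with $V_i$ smooth and vanishing to infinite order at $0$. Moreover $u$ does not vanish identically in any neighbourhood of $0$.
\end{lem}

\begin{proof}
The inequalities in \eqref{dom} imply $S_i^*\cap S_{i'}=\emptyset$. For small $|w|$ we have $|F^{(d)}(w)|\ge|F(w)|$ and $|F^{(l)}(w)|\le C_l|w|^{-C_l}|F(w)|$. On $S_i^*$ we have $|F(w_{i'})|\ge\exp(-\kappa^{-\gamma}|w_i|^{-\gamma})$. Thus every derivative of $e_i$ and of $f_i$ is bounded on $S_i^*$ by
\[
C|w_i|^{-C}\exp(-c|w_i|^{-\gamma})\,|F(w_{i'})|,\qquad c=\cos\pi\gamma-\kappa^{-\gamma}>0 .
\]
In particular $|T_iu|\ge\frac12|c_i||F(w_{i'})|>0$ on $S_i^*$ near $0$. Since $S_1^*$ is a cone, this proves the last assertion. Set $V_i=f_i/T_iu$ on $S_i^*$ and $V_i=0$ elsewhere. This function is smooth where $w_i\ne0$, and each of its derivatives is $O(|w_i|^{-C}\exp(-c|w_i|^{-\gamma}))$. So it is smooth, and flat on $\{w_i=0\}$.
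\end{proof}

In each case below we first fix $\varepsilon$ and $\kappa$, and then $\gamma$. All the operators $T_i$ will have order at most $m$.

\medskip
\emph{First case: \textup{(I)} fails.} Suppose that for every real $\xi'$ we had
\[
P(\xi',\zeta_n)=P(e_n)\big(\zeta_n^2+\alpha(\xi')\zeta_n+\beta(\xi')\big)^m
\]
with real $\alpha,\beta$. The coefficients of $\zeta_n^{2m-1}$ and $\zeta_n^{2m-2}$ would show that $\alpha$ is linear and $\beta$ is quadratic, and (I) would hold. So, after an orthogonal change of $x'$, the set of roots of $P(1,0,\dots,0,\cdot)$ is not a single conjugate pair. We work with functions of $(x_1,x_n)$ only.

For a root $\nu$, let $z_\nu=x_1+\nu x_n$. Let $X_\pm$ be spanned by the functions $x_n^je^{z_\nu}$ with $\pm\im\nu>0$ and $j$ less than the multiplicity of $\nu$. By the Lopatinskii condition at $\xi'=\pm e_1$ and homogeneity, the boundary operators map each of $X_\pm$ bijectively onto $\C^me^{x_1}$. Hence, for each root with $\im\nu>0$, there is $y\in X_-\setminus\{0\}$ such that $e^{z_\nu}+y$ solves \eqref{model}.

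Choose a ray in the open half-plane $x_n>0$, and $a\in\C$, of any prescribed modulus, such that $az_\nu<0$ on this ray. If $\varepsilon$ is small, then $az\notin\Sigma$ whenever $\im z\le0$ and $z\neq0$, and $\{az_\nu\in\Sigma\}$ is a thin wedge around the ray. Let $U_{\nu,a}$ be obtained from $e^{z_\nu}+y$ by the transfer rule. It satisfies the boundary conditions everywhere. Let $P_-=\prod_{\im\nu'<0}(\partial_n-\nu'\partial_1)$, the roots being counted with multiplicity. Both $P(\partial)$ and $P_-$ annihilate the terms coming from $y$, so
\[
P(\partial)U_{\nu,a}=P(\partial)\big((\chi F)(az_\nu)\big),\qquad P_-U_{\nu,a}=P_-\big((\chi F)(az_\nu)\big).
\]
Outside the wedge, the first function is zero and the second is a non-zero multiple of $F^{(m)}(az_\nu)$.

The reflection $x_1\mapsto-x_1$ exchanges the two half-planes of roots. Up to this reflection, there are two possibilities.

(a) There are two distinct roots $\nu_1,\nu_2$ with positive imaginary part. Then $|z_{\nu_1}|/|z_{\nu_2}|$ is not constant in $x_n>0$. So we can choose two rays and $a_1,a_2$ as above such that, with $w_i=a_iz_{\nu_i}$, we have $|w_{i'}|>|w_i|$ on the $i$-th ray. For small $\varepsilon$, Lemma \ref{glue} applies to $u=U_{\nu_1,a_1}+U_{\nu_2,a_2}$ with $T_1=T_2=P_-$.

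(b) There are only two distinct roots, with $\im\nu_1>0>\im\nu_2$ and $\nu_2\ne\bar\nu_1$. Then $|z_{\nu_1}|\ne|z_{\nu_2}|$ on some ray, and by the reflection we may assume $|z_{\nu_1}|<|z_{\nu_2}|$ there. Here $y=p(x_n)e^{z_{\nu_2}}$ with $p\ne0$ and $\deg p<m$. Lemma \ref{glue} applies to $u=U_{\nu_1,a}$, with $w_i=az_{\nu_i}$, $f_2=0$, $S_2^*=\emptyset$ and $T_1=(\partial_n-\nu_2\partial_1)^{\deg p}$.

\medskip
\emph{Second case: \textup{(I)} holds and \textup{(II)} fails.} We may assume $P(\partial)=\Delta^m$; normality is preserved by the change of variables. There is $\zeta$ with $\zeta\cdot\zeta=0$, $\zeta_n\ne0$ and $\det\cM(\zeta)=0$. After multiplying it by a scalar, we have $\zeta_n<0$, and $\re\zeta$, $\im\zeta$ are orthonormal. If $\re\zeta'=0$, then $\zeta=(i\xi',-|\xi'|)$, against the Lopatinskii condition. Hence $n\ge3$, and after an orthogonal change of $x'$
\[
z_1:=\zeta\cdot x=x_1\cos\vartheta-x_n\sin\vartheta+ix_2,\qquad0<\vartheta<\pi/2 .
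\]
Problem \eqref{model} has a solution $p_1(x_n)e^{z_1}$ with $p_1\ne0$ and $\deg p_1<m$.

Let $z_2=x_1+ix_2$. Every function $p(x_n)e^{z_2}$ with $\deg p\le m$ is annihilated by $\Delta^m$. These functions form a space of dimension $m+1$, and there are $m$ boundary conditions. So \eqref{model} also has a solution $p_2(x_n)e^{z_2}$ with $p_2\ne0$ and $\deg p_2\le m$.

Set $c=\sqrt{\cos\vartheta}$, $a_1=-1$, $a_2=ic$ and $w_i=a_iz_i$. Choose $\varepsilon$ so that $\kappa=c^{-1}\cos\varepsilon>1$. On $S_1$, since $x_n\ge0$,
\[
|w_2|\ge c\,x_1\ge c^{-1}\re z_1\ge\kappa|w_1| .
\]
On $S_2$,
\[
|w_1|\ge x_2\ge|z_2|\cos\varepsilon=\kappa|w_2| .
\]
These are the inequalities in \eqref{dom}. Each $w_i$ maps $\{x_n=0\}$ onto $\C$, so $S_i^*\ne\emptyset$.

On $\{x_n=0\}$ we have $b_k(\partial)W[p_i,z_i,a_i]=g_{ik}(w_i)$, where $g_{ik}\in\cE$ is supported in $\Sigma$ by the transfer rule. We remove these errors. By \eqref{leib}, the trace of $b_k(\partial)(x_n^j\varphi(w_i))$ is zero if $j>m_k$, and equals $m_k!\,b_k(e_n)\varphi(w_i)$ if $j=m_k$. By normality we can thus determine, in increasing order of $m_k$, functions $\varphi_{ik}\in\cE$ supported in $\Sigma$ such that
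\[
u_i=W[p_i,z_i,a_i]-\sum_kx_n^{m_k}\varphi_{ik}(w_i)\in\cE(w_i)
\]
satisfies all the boundary conditions. The function $f_i=\Delta^mu_i$ vanishes outside $S_i$. Take
\[
T_1=\partial_n^{\deg p_2},\qquad T_2=(\partial_n+\tan\vartheta\,\partial_1)^{\deg p_1}.
\]
We have $\partial_nz_2=0$ and $(\partial_n+\tan\vartheta\,\partial_1)z_1=0$. So, outside $S_{i'}$, the function $T_iu_{i'}$ is a non-zero multiple of $F^{(\deg p_{i'})}(w_{i'})$. Lemma \ref{glue} applies to $u=u_1+u_2$, with $e_i=T_iu_i$.

In all cases $u$ satisfies the boundary conditions and vanishes to infinite order at $0$. This proves Theorem \ref{iff}. \qed

\section{Appendix}

\subsection*{Proof of Proposition \ref{sing}}

Here $X\lesssim Y$ means $X\le C(1+|\sigma|)^CY$. We start with the Laplacian.

\begin{lem}\label{neu}
Let $\sigma\in\mathbb Z+\frac12$, $s\ge0$, $f\in V^s_{\sigma-2}$ and $G\in V^{s+1}_{\sigma-1}$. There is a unique $w\in V^2_\sigma$ with $\Delta w=f$ in $\R^n_+$ and $\partial_nw=G$ on $\{x_n=0\}$, and
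\[
\|w\|_{V^{s+2}_\sigma}\lesssim\|f\|_{V^s_{\sigma-2}}+\|G\|_{V^{s+1}_{\sigma-1}} .
\]
A harmonic function in $V^2_\sigma$ with zero trace vanishes identically.
\end{lem}

\begin{proof}
Write $x=e^t\omega$, with $\omega$ in the upper hemisphere $\mathbb S_+$, and $W=e^{-\sigma t}w$. The problem becomes a Neumann problem on $\R\times\mathbb S_+$ for the operator $(\partial_t+\sigma)(\partial_t+\sigma+n-2)+\Delta_{\mathbb S}$. In the weak formulation, the data define an element of $(H^1)^*$ of norm $\lesssim\|f\|_{V^0_{\sigma-2}}+\|G\|_{V^1_{\sigma-1}}$. The Neumann eigenvalues of $-\Delta_{\mathbb S}$ on $\mathbb S_+$ are $l(l+n-2)$, with $l\ge0$ an integer. After a Fourier transform in $t$, the operator acts on the $l$-th eigenspace as multiplication by
\[
(\sigma+i\xi-l)(\sigma+i\xi+l+n-2).
\]
Each factor has modulus at least $\max\{\frac12,|l+i\xi|-|\sigma|-n\}$. So the product has modulus $\gtrsim1+l^2+\xi^2$. This gives existence, uniqueness and the bound in $H^1(\R\times\mathbb S_+)$, hence in $V^1_\sigma$. The Dirichlet eigenvalues are among the same numbers, which gives the last assertion.

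For the higher derivatives, cover $\R^n_+$ by balls $B_\varrho(y)$ with $\varrho=|y|/(8(1+|\sigma|))$, whose doubles have bounded overlap. On each double the weight $|x|^{-\sigma}$ varies by a bounded factor. Summing the local estimates for the Neumann problem over these balls costs only a power of $1+|\sigma|$.
\end{proof}

Let $V^\infty_\sigma=\bigcap_sV^s_\sigma$, and let $\cH_\sigma$ be the space of harmonic functions in $V_\sigma^\infty$. For $\sigma\in\mathbb Z+\frac12$, the map $\partial_n:\cH_{\sigma+1}\to\cH_\sigma$ is bijective. Indeed, it is injective by Neumann uniqueness. Given $h\in\cH_\sigma$, let $Jh\in\cH_{\sigma+1}$ solve the Neumann problem with datum $h$; then $\partial_nJh-h$ is harmonic with zero trace, so it vanishes. Moreover, for $s\ge1$,
\begin{equation}\label{J}
\|Jh\|_{V^{s+1}_{\sigma+1}}\lesssim\|G\|_{V^s_\sigma}\qquad\text{whenever }G=h\text{ on }\{x_n=0\}.
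\end{equation}

We now prove \eqref{singest}. Let $\mathcal F$ be the quantity in brackets there. By density we may assume that $w$ is smooth: if $w_i\to w$ in $H^{2m}$, replace $G_k$ by $G_k+b_k(\partial)(w_i-w)$. Solving $m$ Neumann problems with zero boundary data, we find $w_0\in V^\infty_\sigma$ with $\Delta^mw_0=\Delta^mw$ and $\|w_0\|_{V^{2m}_\sigma}\lesssim\mathcal F$. The function $v=w-w_0\in V_\sigma^\infty$ satisfies $\Delta^mv=0$, and we claim that
\[
v=\sum_{j=0}^{m-1}x_n^jh_j,\qquad h_j\in\cH_{\sigma-j}.
\]
For harmonic $h$ we have $\Delta^j(x_n^jh)=2^jj!\,\partial_n^jh$. So, if $\Delta^{j+1}v=0$ and $h_j=J^j\Delta^jv/(2^jj!)$, then $\Delta^j(v-x_n^jh_j)=0$. The claim follows by induction.

Define $H_k=\sum_jb_k^{(j)}(\partial)h_j\in\cH_{\sigma-m_k}$. By \eqref{leib}, $H_k=G_k-b_k(\partial)w_0$ on $\{x_n=0\}$. Since $2m-m_k\ge1$ and $K\geq1$, we can apply \eqref{J} $K$ times and obtain
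\[
\|J^KH_k\|_{V^{2m-m_k+K}_{\sigma-m_k+K}}\lesssim\mathcal F .
\]
The $h_j$ are harmonic, so \eqref{ident} gives $\partial_n^Kh_j=\sum_kc_{jk}(\partial)H_k$. As $\partial_n$ is injective on our spaces,
\[
h_j=\sum_kc_{jk}(\partial)J^KH_k .
\]
The order of $c_{jk}(\partial)$ is $K+j-m_k\le2m-m_k+K$. Hence $\|h_j\|_{V^0_{\sigma-j}}\lesssim\mathcal F$, and therefore $\|w\|_{V^0_\sigma}\lesssim\mathcal F$. Summing \eqref{local} over the balls used in Lemma \ref{neu} yields \eqref{singest}. \qed

\subsection*{Proof of Proposition \ref{reg}}

From now on $X\lesssim Y$ means $X\le\mu^{-C}Y$. Finitely many terms will be absorbed, each carrying a factor $\delta$ or $\tau^{-1/2}$. This is legitimate if $C_2$ is chosen large enough at the end.

The first lemma is the classical interior estimate, see \cite[Chapter 8]{Ho}. We include the proof in order to track the dependence on $\mu$.

\begin{lem}\label{int}
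If $w\in H^{2m}$ has compact support in $\R^n_+\cap\{1/8<|x|<3\}$, then $\|w\|_{2m,\phi}\lesssim\tau^{m/2}\|Lw\|_{0,\phi}$.
\end{lem}

\begin{proof}
Let $\rho=|x-\mu e_n|$, $e=(x-\mu e_n)/\rho$ and $h=1+2\mu t$. Then
\[
\nabla\phi=-\rho^{-1}he,\qquad D^2\phi=\rho^{-2}\big((2h+2\mu)e\otimes e-hI\big).
\]
With $\lambda=\rho^{-2}(h+\mu)$, it follows that
\begin{equation}\label{conv}
D^2\phi+\lambda I\ge c\mu I,\qquad D^2\phi\nabla\phi\cdot\nabla\phi-\lambda|\nabla\phi|^2\ge c\mu .
\end{equation}
Fix $j$, and let $a=(a_j^{pq})$ and $X=a\nabla\phi$. For real $w$ and $v=e^{\tau\phi}w$ we have
\[
e^{\tau\phi}\dv(a\nabla w)=Sv-\tau Tv+O(\tau)v,
\]
where $Sv=\dv(a\nabla v)+\tau^2(X\cdot\nabla\phi)v$ and $Tv=2X\cdot\nabla v+(\Delta\phi+2\lambda)v$. Integration by parts and \eqref{small} give
\begin{align*}
-\int Sv\,Tv={}&2\int(D^2\phi+\lambda I)\nabla v\cdot\nabla v+2\tau^2\int\big(D^2\phi\nabla\phi\cdot\nabla\phi-\lambda|\nabla\phi|^2\big)v^2\\
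&+O(\delta+\tau^{-1})\int(|\nabla v|^2+\tau^2v^2).
\end{align*}
Now $\int(Sv-\tau Tv)^2\ge-2\tau\int Sv\,Tv$. By \eqref{conv} we get $(\mu\tau)^{1/2}\|w\|_{1,\phi}\le C\|\dv(a\nabla w)\|_{0,\phi}$. This extends to complex $w$, and $\dv(a\nabla\cdot)$ can be replaced by $A_j$ because the difference is of first order. By ellipticity,
\[
\|w\|_{2,\phi}\le C\big(\|A_jw\|_{0,\phi}+\tau\|w\|_{1,\phi}\big)\lesssim\tau^{1/2}\|A_jw\|_{0,\phi}.
\]
We apply this to the derivatives of $w$ up to order $s\le2m-2$. The commutators contribute $\lesssim\tau^{1/2}\|w\|_{s+1,\phi}\le\tau^{-1/2}\|w\|_{s+2,\phi}$, and are absorbed. So $\|w\|_{s+2,\phi}\lesssim\tau^{1/2}\|A_jw\|_{s,\phi}$.

With $w_0=w$ and $w_j=A_j\cdots A_1w$, iteration gives $\|w_j\|_{2m-2j,\phi}\lesssim\tau^{(m-j)/2}\|w_m\|_{0,\phi}$. Since $R_j$ has order at most $3(m-j)/2$,
\[
\|R_jw_j\|_{0,\phi}\le C\delta\tau^{-(m-j)/2}\|w_j\|_{2m-2j,\phi}\lesssim\delta\|w_m\|_{0,\phi}.
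\]
Hence $\|w_m\|_{0,\phi}\le2\|Lw\|_{0,\phi}$, and the lemma follows.
\end{proof}

Let $\kappa=\mu/(20(m+2))$. The next estimate loses no power of $\tau$. The loss is placed in the weight instead.

\begin{lem}\label{ode}
Let $\psi(x)=\eta\cdot x$, with $|\eta|\le C$ and $\eta_n\ge\kappa$. Let $L'$ and $\cB_k'$ be homogeneous constant coefficient operators of orders $2m$ and $m_k$, whose coefficients differ by at most $C\delta$ from those of $\Delta^m$ and $b_k(\partial)$. If $w\in H^{2m}(\R^n_+)$ has bounded support and $\cB_k'w=G_k$ on $\{x_n=0\}$, then
\[
\|w\|_{2m,\psi}\lesssim\|L'w\|_{0,\psi+\kappa x_n}+\sum_k\|G_k\|_{2m-m_k,\psi+\kappa x_n}.
\]
\end{lem}

\begin{proof}
Let $U(\xi',x_n)$ be the Fourier transform in $x'$ of $e^{\tau\eta'\cdot x'}w$. The tangential gradient becomes $\zeta'=i\xi'-\tau\eta'$. Fix $\xi'$, put $\Lambda=\tau+|\xi'|$, and set
\[
|U|_{s,\theta}^2=\sum_{j\le s}\Lambda^{2(s-j)}\int_0^\infty e^{2\tau\theta x_n}|\partial_n^jU|^2dx_n .
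\]
Then $\|w\|_{s,\psi}^2$ is comparable to $\int|U|^2_{s,\eta_n}d\xi'$. For $s\ge1$ and $\theta\geq0$ we have the trace inequality $\Lambda^{s-1/2}|U(0)|\le C|U|_{s,\theta}$.

Let $\omega^2=-\zeta'\cdot\zeta'$ with $\re\omega\ge0$. Then $|\omega|\le C\Lambda$ and $(\re\omega)^2\ge|\xi'|^2-\tau^2|\eta'|^2$. Choose $\theta\in\{\eta_n,\eta_n+\kappa\}$, \emph{depending on $\xi'$}, as far as possible from $\re\omega/\tau$. Then
\begin{equation}\label{gap}
|\re\omega\pm\tau\theta|\ge c\kappa\Lambda .
\end{equation}
Extend $f=(\partial_n^2-\omega^2)^mU$ by zero to $\R$. By \eqref{gap}, $|i\xi_n-\tau\theta\pm\omega|\ge c\kappa(|\xi_n|+\Lambda)$ for all real $\xi_n$. So the Fourier transform in $x_n$ provides $W$ with $(\partial_n^2-\omega^2)^mW=f$ and $|W|_{2m,\theta}\lesssim|f|_{0,\theta}$.

The difference $Z=U-W$ solves the homogeneous equation for $x_n>0$, and $e^{\tau\theta x_n}Z\in L^2$. If $\re\omega<\tau\theta$, then $Z=0$. Otherwise $Z=\sum_{j<m}h_jx_n^je^{-\omega x_n}$ with $h_j\in\C$, and $|\omega|\ge c\kappa\Lambda$. The vector $\zeta=(\zeta',-\omega)$ satisfies $\zeta\cdot\zeta=0$. By \eqref{leib} and \eqref{ident},
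\[
(-\omega)^Kh_j=\sum_kc_{jk}(\zeta)\beta_k,\qquad\beta_k=b_k(\zeta',\partial_n)Z(0).
\]
Thus $|h_j|\lesssim\sum_k\Lambda^{j-m_k}|\beta_k|$. By \eqref{gap} we also have $|x_n^je^{-\omega x_n}|_{2m,\theta}\lesssim\Lambda^{2m-j-1/2}$. Using the trace inequality for $W$, we obtain in both cases
\[
|U|_{2m,\theta}\lesssim|(\partial_n^2-\omega^2)^mU|_{0,\theta}+\sum_k\Lambda^{2m-m_k-1/2}|b_k(\zeta',\partial_n)U(0)| .
\]
Replacing $\Delta^m,b_k(\partial)$ by $L',\cB_k'$ changes the right hand side by at most $C\delta|U|_{2m,\theta}$, which is absorbed. We bound the boundary terms by the trace inequality for the transform of $G_k$. Then we lower $\theta$ to $\eta_n$ on the left and raise it to $\eta_n+\kappa$ on the right. Squaring and integrating in $\xi'$ completes the proof.
\end{proof}

We can now prove \eqref{regest}. Let $\mathcal F$ be the quantity in brackets there, and set
\[
\psi_i=\phi-i\kappa x_n,\qquad E_i=\|w\|_{2m,\psi_i},\qquad i=0,\dots,m+1 .
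\]
We claim the boundary layer inequality
\begin{equation}\label{layer}
E_{i+1}\lesssim\mathcal F+\tau^{-1/2}E_i,\qquad i=0,\dots,m .
\end{equation}
The part of $E_{i+1}$ coming from $\{x_n\ge\tau^{-1/2}\}$ is at most $e^{-\kappa\tau^{1/2}}E_i\le\kappa^{-1}\tau^{-1/2}E_i$.

On the slab $\{0\le x_n\le\tau^{-1/2}\}$ take a partition of unity $\{\chi_y\}$ with $|D^j\chi_y|\le C\tau^{j/2}$. We choose $\chi_y$ supported in a ball of radius $C\tau^{-1/2}$ centred at $y\in\{x_n=0\}$, these balls having bounded overlap. On such a ball, if it meets the support of $w$, the function $\tau\psi_{i+1}$ differs by $O(1)$ from its affine Taylor polynomial at $y$. Moreover $\partial_n\psi_{i+1}(y)\ge\kappa$ by \eqref{phiprop}. We apply Lemma \ref{ode} to $\chi_yw$, with $\eta=\nabla\psi_{i+1}(y)$ and with the principal parts $L',\cB_k'$ of $L,\cB_k$ frozen at $y$. We have
\begin{align*}
L'(\chi_yw)&=\chi_yLw+[L,\chi_y]w+(L'-L)(\chi_yw),\\
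\cB_k'(\chi_yw)&=\chi_yG_k+[\cB_k,\chi_y]w+(\cB_k'-\cB_k)(\chi_yw)\quad\text{on }\{x_n=0\}.
\end{align*}
In each line, the last two terms are bounded, in the norms $\|\cdot\|_{0,\psi_i}$ and $\|\cdot\|_{2m-m_k,\psi_i}$ respectively, by $C\tau^{-1/2}$ times the part of $E_i$ coming from the ball. Indeed, the leading coefficients oscillate by $O(\tau^{-1/2})$, each derivative on $\chi_y$ gains $\tau^{-1/2}$, and lower order terms and derivatives on the coefficients gain $\tau^{-1}$. Summing the squares over $y$ and using $\psi_i\le\phi$, we obtain \eqref{layer}. Iterating it $m+1$ times gives
\begin{equation}\label{iter}
E_{m+1}\lesssim\mathcal F+\tau^{-(m+1)/2}E_0 .
\end{equation}

Finally, let $\chi=\chi(\tau x_n)$ be smooth, equal to $0$ for $x_n\le1/\tau$ and to $1$ for $x_n\ge2/\tau$. In the layer $\{0\le x_n\le2/\tau\}$ the weights $e^{\tau\phi}$ and $e^{\tau\psi_{m+1}}$ are comparable. Therefore
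\[
\|(1-\chi)w\|_{2m,\phi}+\|[L,\chi]w\|_{0,\phi}\le CE_{m+1}.
\]
Lemma \ref{int} applied to $\chi w$, together with \eqref{iter}, gives
\[
E_0\lesssim\tau^{m/2}(\mathcal F+E_{m+1})\lesssim\tau^{m/2}\mathcal F+\tau^{-1/2}E_0 .
\]
The last term is absorbed, and \eqref{regest} follows. \qed

\end{document}
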